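\documentclass[journal]{IEEEtran}
\usepackage{amssymb,amsmath}
\usepackage[noadjust]{cite}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\begin{document}
\title{Universal Bounds on the Scaling Exponent\\ of Polar Codes with Arbitrary Kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Large kernels bring the scaling exponent $\mu$ of polar codes arbitrarily
close to the optimal value $2$. We show that no kernel reaches it. On every
channel with positive information variance, polar codes with kernels of size
at most $\ell$ over alphabets of size at most $q$ have
$\mu\ge 2+c/(q^2\ln(q\ell))$, where $c>0$ is an absolute constant. The
kernels may be nonlinear and may change from node to node. The bound holds
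for any fixed block error probability below $1/2$ under successive
cancellation decoding, with or without a list. For binary kernels we find
the exact law: on every nontrivial binary-input channel, the best exponent is
$2+(4\ln\kappa+o(1))/\ln\ell$, where $\kappa\approx1.6147$ is an explicit
Gaussian integral. Hence kernels of size $\exp((4\ln\kappa+o(1))/\delta)$ are
necessary and sufficient for the exponent $2+\delta$.
\end{abstract}

\section{Introduction}
Polar codes achieve the capacity $I(W)$ of every binary memoryless symmetric
(BMS) channel $W$ under successive cancellation (SC) decoding \cite{Ari09}.
A family of codes has scaling exponent $\mu$ if, at a fixed block error
probability, its gap to capacity decays like $N^{-1/\mu}$ in the
block-length $N$. The best codes have $\mu=2$ \cite{PPV}. For Ar\i kan's
$2\times2$ kernel, Goli, Hassani and Urbanke \cite{GHU} proved $\mu\ge3.553$
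on all BMS channels, with the union bound standing in for the error
probability. This was raised to $3.579$ in \cite{HAU}. The upper bounds
$4.714$ and $4.63$ are given in \cite{MHU} and \cite{WLVG}.

The last open problem in \cite{GHU} asks for a finite-length analysis of the
$\ell\times\ell$ kernels of \cite{KSU}, in the hope that kernels of moderate
size do much better. Progress on it has come from constructions. The exponent
tends to $2$ as $\ell\to\infty$ on large-alphabet erasure channels
\cite{PU}, on the binary erasure channel (BEC) \cite{FHMV}, on BMS channels
\cite{GRY}, and on all discrete memoryless channels \cite{WD}. To obtain
$\mu=2+\delta$, both \cite{FHMV} and \cite{GRY} use kernels of size
$\exp(O(\delta^{-1.01}))$. An explicit kernel of size $64$ has $\mu<3$ on the
BEC \cite{YFV}. In the other direction, we know of no bound valid for all
kernels except $\mu\ge2$. That bound does not rule out that far smaller
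kernels suffice, or that one well-chosen kernel is exactly optimal.

This paper rules out both, and determines the trade-off between kernel size
and exponent in the binary case. We first fix a model broad enough to contain
all the constructions above.

\subsection{Preliminaries}
We write $\log$ for the logarithm in base $2$. A channel $W$ is identified
with a pair $(X,Y)$, where the input $X$ is uniform on a set $\mathcal X$
with $2\le|\mathcal X|\le q$. The notation treats $Y$ as discrete; for other
outputs, sums become integrals. Put $\imath=-\log P(X|Y)$ and
\[
H(W)=\E\imath,\qquad V(W)=\Var\imath .
\]
Then $I(W)=\log|\mathcal X|-H(W)$ is the symmetric capacity and $V(W)$ is the
information variance. For symmetric channels they equal the capacity and the
dispersion. Summing over the unlikely inputs gives
\begin{equation}\label{tail}
\Pr(\imath>t\,|\,Y=y)\le q2^{-t}.
\end{equation}
Hence $V(W)\le v^2$ for some $v=v(q)\ge1$ with $v=O(\log q)$. For binary
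inputs we also use the Bhattacharyya parameter
$Z(W)=2\E\sqrt{P(0|Y)P(1|Y)}$, which satisfies $H(W)\le Z(W)\le1$.

Let $Q$ and $\varphi$ be the tail function and the density of the standard
normal law. The Berry--Esseen theorem states that independent centered
variables $S_j$ of total variance $\sigma^2>0$ satisfy
\begin{equation}\label{BE}
\sup_z\Big|\Pr\Big(\sum_jS_j>\sigma z\Big)-Q(z)\Big|
\le\sigma^{-3}\sum_j\E|S_j|^3 .
\end{equation}
If $\imath'$ is an independent copy of $\imath$, then
\begin{equation}\label{cov}
\Cov(\imath,f(\imath))=\tfrac12\E[(\imath-\imath')(f(\imath)-f(\imath'))].
\end{equation}

\subsection{Channel transform}
A \emph{kernel of size $K$} is any bijection
$\mathcal X^K\to\mathcal U_1\times\dots\times\mathcal U_r$ with
$2\le|\mathcal U_i|\le q$. In particular $r\le K\log q$. Apply it to the
inputs of $K$ independent copies of $W$, and call the result
$(U_1,\dots,U_r)$. The $i$-th synthesized channel $W_i$ has input $U_i$ and
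output $(Y^K,U^{i-1})$. Let $\imath^{(j)}$ be the variable $\imath$ of the
$j$-th copy of $W$, and $\imath_i$ that of $W_i$. The chain rule for
probabilities gives the pointwise identity
\begin{equation}\label{chain}
T:=\sum_{j=1}^K\imath^{(j)}=\sum_{i=1}^r\imath_i .
\end{equation}
Its expectation is the conservation law $KH(W)=\sum_iH(W_i)$.

\subsection{Polarization tree}
Fix $\ell_1,\dots,\ell_n\in\{2,\dots,\ell\}$ and let $N=\ell_1\cdots\ell_n$.
The root of the tree carries $W$. A node $w$ at depth $j<n$ carries a channel
$W_w$ and its own kernel of size $\ell_{j+1}$. Its children, from left to
right, carry the synthesized channels.

Starting from $N$ copies of $W$, a node $w$ at depth $j$ receives
$M_w=\ell_{j+1}\cdots\ell_n$ independent copies of $W_w$, and applies its
kernel to them in groups of $\ell_{j+1}$. Each leaf receives one copy, whose
input we call a leaf symbol. Since kernels are bijections, induction on the
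depth gives two facts.
\begin{itemize}
\item[(F1)] The descendants of $w$ at depth $j'>j$ carry the channels
synthesized from $W_w$ by a single kernel of size
$\ell_{j+1}\cdots\ell_{j'}$, up to a relabeling of outputs.
\item[(F2)] The $M_w$ inputs at $w$ are in bijection with the leaf symbols
below $w$. Knowing the $M_w$ outputs at $w$ is equivalent to knowing $Y^N$
and the leaf symbols to the left of $w$.
\end{itemize}

\subsection{Polar codes}
A \emph{$(q,\ell)$-polar code} is such a tree together with a set of frozen
leaves. The other leaves carry the message, and $NR$ is the sum of the
logarithms of their alphabet sizes. This includes Kronecker powers of a
matrix over a finite field, mixed kernels \cite{PSL} and dynamic kernels
\cite{YB,GRY,WD}. As in \cite{Ari09}, the frozen symbols are uniform and are
known to the receiver. For linear kernels on a BMS channel, their values do
not affect the SC error probability.

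A \emph{successive decoder} visits the leaves from left to right. After each
leaf it holds at most $N$ candidates for the sequence of leaf symbols so far.
This list may be any function of $Y^N$ and of the frozen symbols met so far.
The decoder fails if the true sequence is ever missing from the list. The SC
decoder and the list decoder of \cite{TV}, with list size up to $N$, are
examples. We write $P_e$ for the probability of failure.

\subsection{Main results}
\begin{theorem}\label{main}
There is an absolute constant $c>0$ with the following property. Let $W$ have
at most $q$ inputs and $V(W)>0$, and let $\epsilon\in(0,\frac12)$. There are
$\alpha>0$ and $N_0$, depending only on $W$, $q$ and $\epsilon$, such that
every $(q,\ell)$-polar code of length $N\ge\max(N_0,\ell^3)$ with
$P_e\le\epsilon$ under a successive decoder satisfies
\begin{equation}\label{gap}
I(W)-R\ge\frac{\alpha N^{-1/\mu}}{\ell^2\log^4N},
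\qquad \mu=2+\frac{c}{q^2\ln(q\ell)} .
\end{equation}
\end{theorem}

For a binary-input $W$ and a fixed $\epsilon\in(0,\frac12)$, let
$\mu^*(W,\ell)$ be the infimum of those $\mu>0$ for which there are
arbitrarily long $(2,\ell)$-polar codes with $P_e\le\epsilon$ under a
successive decoder and $I(W)-R\le N^{-1/\mu}$. Put
\[
\kappa=\int_{-\infty}^{\infty}\sqrt{Q(z)(1-Q(z))}\,dz\approx1.6147 .
\]

\begin{theorem}\label{sharp}
As $\ell\to\infty$,
\begin{equation}\label{law}
\mu^*(W,\ell)=2+\frac{4\ln\kappa+o(1)}{\ln\ell},
\end{equation}
uniformly over all binary-input channels $W$ with $0<I(W)<1$. The right side
is achieved by linear, node-dependent kernels under SC decoding, with
$P_e\le1/N$.
\end{theorem}

We make four comments.

1) The smallest binary kernels that give $\mu\le2+\delta$ have size
$\exp((4\ln\kappa+o(1))/\delta)$, where $4\ln\kappa\approx1.917$. So the
exponential sizes in \cite{FHMV,GRY} are unavoidable. To this order, the BEC
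has no advantage over other channels.

2) Theorem~\ref{main} allows $\ell$ to grow with $N$. If $q$ is fixed and
$\ell$ is at most a power of $\log N$, the gap is at least
$N^{-1/2}\exp(\Omega(\log N/\log\log N))$. This range contains every kernel
size for which exhaustive kernel processing takes polynomial time.

3) The lower bounds concern the block error probability itself, and not the
union bound. The distinction is the first open problem in \cite{GHU}.

4) The constant $\kappa$ is due to Pfister and Urbanke \cite{PU}. They
obtained it from a non-rigorous Gaussian approximation for Reed--Solomon
kernels on erasure channels. Theorem~\ref{sharp} shows that it governs the
best binary kernels on every binary-input channel.

Like \cite{GHU}, we bound from below a concave measure of the unpolarized
channels and then pass to the rate. Our measure is built from the variance of
$\imath$, whose behavior under the $2\times2$ kernel was studied in
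\cite{Ari16}. By \eqref{chain} and the triangle inequality,
$\sum_i\sqrt{V(W_i)}\ge\sqrt{KV(W)}$, and equality at every step would
correspond to $\mu=2$. Section~\ref{speed} shows that every large kernel
loses a constant factor in an inequality of this kind. Section~\ref{proof1}
multiplies these losses along the tree and proves Theorem~\ref{main}.
Section~\ref{proof2} proves Theorem~\ref{sharp}, and Section~\ref{open} lists
what remains open.

\section{Universal bounds on the speed of polarization}\label{speed}
Let $\theta=\theta(q)\ge9\log(2q)$ be a truncation level. Its value is fixed
in the proof of Lemma~\ref{general}, and nothing before that depends on the
choice. Put $\psi(t)=\min(t,\theta)$ and
\[
\Phi(W)=\Cov(\imath,\psi(\imath)).
\]
Since $\psi$ is nondecreasing and $1$-Lipschitz, \eqref{cov} gives
\begin{equation}\label{sandwich}
\Var\psi(\imath)\le\Phi(W)\le V(W)\le v^2 .
\end{equation}
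If $V(W)>0$, then $\Phi(W)>0$, because $\Pr(\imath<\theta)>0$. We abbreviate
$\Phi_i=\Phi(W_i)$, and likewise for the other parameters and for the nodes
of a tree. For $\eta>0$ let
\[
g(t)=\min(t,\sqrt{\eta t}).
\]

\begin{definition}
Let $1<\lambda\le2$, $0<\eta\le1$ and $A\ge4v^2$. The triple
$(\lambda,\eta,A)$ is \emph{admissible for $q$} if
\begin{equation}\label{adm}
\sum_ig(\Phi_i)\ge\lambda\sqrt{\eta K\Phi(W)}
\end{equation}
for every channel $W$ and every kernel, of any size $K$, such that all
alphabets have size at most $q$ and $K\Phi(W)\ge A$.
\end{definition}

\subsection{A test variable}
We obtain \eqref{adm} by correlating both sides of \eqref{chain} with a
nearly Gaussian variable. Let $s=\sqrt{K\Phi(W)}>0$ and
\[
\Gamma=\frac1s\sum_{j=1}^K\big(\psi(\imath^{(j)})-\E\psi(\imath)\big)+\xi .
\]
Here $\xi$ is an independent centered Gaussian, possibly zero, chosen so that
$\Var\Gamma=1$. This is possible by \eqref{sandwich}.

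\begin{lemma}\label{test}
We have $\sup_z|\Pr(\Gamma>z)-Q(z)|\le\theta/s$. If $f$ is bounded,
nondecreasing, Lipschitz and piecewise smooth, then
\begin{equation}\label{slope}
\Cov(T,f(\Gamma))\ge s\,\E\inf_{|u|\le2\theta/s}f'(\Gamma+u).
\end{equation}
\end{lemma}
\begin{IEEEproof}
The $K$ summands of $\Gamma$ are bounded by $\theta/s$ and have total
variance at most $1$. So their third absolute moments add up to at most
$\theta/s$. Split $\xi$ into many small independent Gaussians and apply
\eqref{BE} to get the first claim.

Let $\zeta=(\psi(\imath^{(1)})-\E\psi(\imath))/s$ and
$\bar f(u)=\E f(\Gamma-\zeta+u)$. Let $m$ be the expectation on the right of
\eqref{slope}. On $|u|\le\theta/s$, the function $\bar f$ has slope at least
$m$. Since $\zeta$ is a nondecreasing function of $\imath^{(1)}$, symmetry
and \eqref{cov} give
\[
\Cov(T,f(\Gamma))=K\Cov(\imath^{(1)},\bar f(\zeta))
\ge\frac{Km\Phi(W)}s=sm.
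\]
\end{IEEEproof}

\subsection{Binary alphabets}
\begin{lemma}\label{binary}
For every $\lambda\in(1,\kappa)$ there are $\eta$ and $A$ such that
$(\lambda,\eta,A)$ is admissible for $q=2$.
\end{lemma}
\begin{IEEEproof}
We first show that every binary-input channel has
\begin{equation}\label{PhiH}
\Phi\ge H(1-H).
\end{equation}
Since $\Phi\ge\E[\imath\psi(\imath)]-H^2$, it is enough to prove
$\E[\imath(\psi(\imath)-1)\,|\,Y=y]\ge0$. Let the posterior be $(p,1-p)$ with
$0<p\le\frac12$, and put $x=-\log p$ and $x'=-\log(1-p)$. The conditional
expectation equals
\[
px(\psi(x)-1)-(1-p)x'(1-x').
\]
We have $px\ge(1-p)x'$, because the difference is concave in $p$ and vanishes
at $0$ and $\frac12$. We also have $\psi(x)-1\ge1-x'\ge0$, because
$x+x'\ge2$ and $\theta\ge2$. This proves \eqref{PhiH}.

For $a\in(0,1)$ let $\Delta_a(h)=\min(h(1-a),a(1-h))$. Let $S=\{i:H_i>a\}$
and $k=|S|$. Then
\[
\sum_{i\in S}H_i\le H(U_S|Y^K)\le1+\E\min(T,k).
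\]
The first step removes conditioning. For the second, bound the entropy by the
cross-entropy with the law $\frac12(P(u_S|y)+2^{-k})$, and use
$P(U_S|Y^K)\ge2^{-T}$. Hence, for any random variable $B\in[0,1]$ with mean
$a$,
\begin{align*}
1+\sum_i\Delta_a(H_i)&=1+(1-a)\E T+ak-\sum_{i\in S}H_i\\
&\ge\E[(1-a)(T-k)^++a(k-T)^+]\\
&\ge\E[(T-k)(B-a)]=\Cov(T,B).
\end{align*}

Consider any sequence of channels and kernels with $s\to\infty$. Fix
$\tau>0$ and take $B=Q((z_0-\Gamma)/\tau)$, with $z_0$ chosen so that
$\E B=a$. By Lemma~\ref{test}, $\Gamma$ converges in law to a standard
normal, so $z_0\to\sqrt{1+\tau^2}\,Q^{-1}(a)$. The derivative of
$z\mapsto Q((z_0-z)/\tau)$ is bounded and uniformly continuous. So the
expectation in \eqref{slope} tends to $\varphi(Q^{-1}(a))/\sqrt{1+\tau^2}$.
Letting $\tau\to0$ gives
\begin{equation}\label{tent}
\liminf\frac1s\sum_i\Delta_a(H_i)\ge\varphi(Q^{-1}(a))
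=\int\Delta_a(Q(z))\,dz .
\end{equation}
The equality follows by integrating separately on the two sides of
$Q^{-1}(a)$.

The function $F(h)=g(h(1-h))/\sqrt\eta$ is concave and Lipschitz, and it
vanishes at $0$ and $1$. Hence $F=\int\Delta_a\,\nu(da)$ for the positive
measure $\nu=-F''$. By \eqref{PhiH}, \eqref{tent} and Fatou's lemma,
\[
\liminf\frac1{s\sqrt\eta}\sum_ig(\Phi_i)\ge\int F(Q(z))\,dz .
\]
As $\eta\downarrow0$, the right side increases to $\kappa$. Fix $\eta$ for
which it exceeds $\lambda$. Since the sequence was arbitrary, \eqref{adm}
holds whenever $s$ is large enough.
\end{IEEEproof}

\subsection{General alphabets}
For larger alphabets the loss comes from integrality. If $\imath$ barely
varies given $Y=y$, then the posterior is almost uniform on a subset, so its
entropy is close to
\[
\mathcal L=\{\log1,\log2,\dots,\log q\}.
\]
A variable that stays close to $q$ points cannot follow a Gaussian. To make
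this precise, define the following functions of $Y$:
\begin{gather*}
G=\E[\imath\,|\,Y],\qquad e=\E[(\imath-\theta)^+\,|\,Y],\\
\rho=\Cov(\imath,\psi(\imath)\,|\,Y).
\end{gather*}
In this subsection, $C$ and the implied constants are absolute. In
particular, they do not depend on $\theta$.

\begin{lemma}\label{flat}
We have
\begin{gather}
e\le\frac{4\rho}{\theta-\log(2q)},\qquad
\dist(G,\mathcal L)\le C\rho,\label{flat1}\\
\Phi(W)\ge\Var G+\tfrac12\E\rho .\label{flat2}
\end{gather}
\end{lemma}
\begin{IEEEproof}
Condition on $Y=y$, and let $a$ be the smallest median of $\imath$. By
\eqref{tail}, $a\le\log(2q)$. Given $\imath$, an independent copy $\imath'$
lies weakly on the other side of $a$ with probability at least $\frac12$. So
\eqref{cov} gives
\begin{equation}\label{huber}
\E[(\imath-a)(\psi(\imath)-a)]\le4\rho .
\end{equation}
The integrand is at least $(\theta-a)(\imath-\theta)^+$, which proves the
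bound on $e$.

The integrand is also at least $\min((\imath-a)^2,|\imath-a|)$. Let $S$ be
the nonempty set of inputs with $|\imath-a|\le1$, and let
$u=\E[\imath-a;S]$. By \eqref{huber}, each of $u^2$, $\E[(\imath-a)^2;S]$,
$\Pr(S^c)$ and $\E[|\imath-a|;S^c]$ is at most $4\rho$. Therefore
$G=a+u+O(\rho)$ and
\[
|S|=\E[2^{\imath};S]=2^a\big(1+u\ln2+O(\rho)\big).
\]
If $\rho$ is below a small absolute constant, then
$\log|S|=a+u+O(\rho)$, so $\dist(G,\mathcal L)=O(\rho)$. Otherwise the same
bound holds because $\dist(G,\mathcal L)\le\frac12$.

Now remove the conditioning. The law of total covariance and
$0\le G\le\log q$ give
\[
\Phi(W)=\E\rho+\Cov(G,G-e)\ge\E\rho+\Var G-\log q\;\E e .
\]
Since $\theta\ge9\log(2q)$, we have $\log q\;\E e\le\frac12\E\rho$.
\end{IEEEproof}

\begin{lemma}\label{gauss}
There is an absolute $c_0\in(0,1)$ such that, for any standard normal
$\Gamma_0$ on the same probability space as $G$,
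\[
\Cov(G,\Gamma_0)\le(1-c_0q^{-2})\sqrt{\Phi(W)} .
\]
Moreover, $\E|G-\E G|\le Cq\,\Phi(W)$.
\end{lemma}
\begin{IEEEproof}
Write $D=\dist(G,\mathcal L)$, so that $D^2\le D$. By Lemma~\ref{flat},
$\Phi(W)\ge\Var G+c_1\E D$ for an absolute $c_1\in(0,1]$. Let
$b=\Cov(G,\Gamma_0)$ and $G=\E G+b\Gamma_0+J$, so that $\Var G=b^2+\E J^2$.
Then
\begin{align*}
\Phi(W)-b^2&\ge c_1\E[J^2+D^2]\\
&\ge\frac{c_1}2\,\E\dist(\E G+b\Gamma_0,\mathcal L)^2
\ge\frac{c_1b^2}{2q^2}.
\end{align*}
The last step is the Gaussian rate-distortion bound: a $q$-point quantizer of
a Gaussian of variance $b^2$ has mean squared error at least $b^2/q^2$. This
proves the first claim.

Let $G_*$ be a point of $\mathcal L$ nearest to $G$, and let primes denote an
independent copy. Distinct points of $\mathcal L$ are at least $1/q$ apart,
so
\begin{align*}
\E|G-\E G|&\le\E|G-G'|\le2\E D+q\E(G_*-G_*')^2\\
&\le2\E D+6q(\Var G+\E D^2).
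\end{align*}
This is at most $Cq\,\Phi(W)$.
\end{IEEEproof}

\begin{lemma}\label{general}
For every $q$ there is a choice of $\theta$ and an admissible triple with
$\lambda=1+c_0/(10q^2)$ and $A/\eta\le q^{C}$.
\end{lemma}
\begin{IEEEproof}
Put
\[
\delta=\frac{c_0}{10q^2},\qquad t=1+\frac1\delta,\qquad
\theta=9\log(2q)+\frac{16tv}{\delta}.
\]
Let $f$ clip its argument to $[-t,t]$. Take $\sqrt A=4t^2\theta/\delta^2$,
and assume $s\ge\sqrt A$. By \eqref{slope} and Chebyshev's inequality,
\begin{equation}\label{lower}
\Cov(T,f(\Gamma))\ge s\Pr(|\Gamma|<t-1)\ge(1-\delta)s .
\end{equation}

Enlarge the probability space so that $\Gamma$ and a standard normal
$\Gamma_0$ are nondecreasing functions of one uniform variable. Then
$\E|f(\Gamma)-f(\Gamma_0)|$ is the $L^1$ distance between their distribution
functions on $[-t,t]$. By Lemma~\ref{test} it is at most $2t\theta/s$. Also
$|f(\Gamma_0)-\Gamma_0|\le\Gamma_0^2/(4t)$. Hence
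\begin{equation}\label{couple}
\|f(\Gamma)-\Gamma_0\|_2\le2t\sqrt{\theta/s}+\frac{\sqrt3}{4t}\le2\delta .
\end{equation}

We now use the other side of \eqref{chain}. Write $\imath_i=G_i+a_i+b_i$,
where
\[
a_i=\psi(\imath_i)-\E[\psi(\imath_i)\,|\,Y^K,U^{i-1}],\quad
b_i=(\imath_i-\theta)^+-e_i .
\]
The $a_i$ are martingale differences, and
$\E a_i^2\le\E\rho_i\le2\Phi_i$ by \eqref{cov} and \eqref{flat2}. Since
$\Var f(\Gamma)\le1$,
\[
\Cov\Big(\sum_ia_i,f(\Gamma)\Big)\le\Big(2\sum_i\Phi_i\Big)^{1/2}.
\]
By Lemma~\ref{flat} and the choice of $\theta$,
\[
\Cov(b_i,f(\Gamma))\le2t\,\E e_i\le\frac{\delta\Phi_i}v
\le\delta\min(\Phi_i,\sqrt{\Phi_i}).
\]
By Lemma~\ref{gauss}, \eqref{couple} and $\Var G_i\le\Phi_i$,
\[
\Cov(G_i,f(\Gamma))\le\min\big((1-8\delta)\sqrt{\Phi_i},\;Ctq\,\Phi_i\big).
\]
Choose $\sqrt\eta=(1-7\delta)/(Ctq+1)$ and put
$\Sigma=\sum_ig(\Phi_i)/\sqrt\eta$. Then $\sum_i\Phi_i\le v\Sigma$. Adding
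the three bounds and comparing with \eqref{lower} gives
\[
(1-\delta)s\le(1-7\delta)\Sigma+\sqrt{2v\Sigma}.
\]
If $\Sigma<(1+\delta)s$, the right side is at most
$(1-6\delta)s+2\sqrt{vs}$. This is at most $(1-5\delta)s$, because
$s\ge4v/\delta^2$, and we have a contradiction. So $\Sigma\ge(1+\delta)s$,
which is \eqref{adm}. Finally, $t$, $\theta$, $A$ and $1/\eta$ are all
bounded by fixed powers of $q$.
\end{IEEEproof}

\section{Proof of Theorem~\ref{main}}\label{proof1}
Fix an admissible triple $(\lambda,\eta,A)$ and a $(q,\ell)$-polar code. Put
\begin{equation}\label{beta}
\beta=\frac12+\frac{\ln\lambda}{\ln(A\ell/\eta)} .
\end{equation}
We have $\frac12<\beta<1$, since $A/\eta\ge4\ge\lambda^2$. The first lemma
iterates \eqref{adm}.

\begin{lemma}\label{cut}
Let $\mathcal B$ be a set of nodes that meets every root-to-leaf path exactly
once. Suppose that $M_u\Phi_u\ge A$ for every proper ancestor $u$ of a node
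of $\mathcal B$. Then
\[
\sum_{w\in\mathcal B}M_w\Phi_w\ge\min(\eta,\Phi(W))\,N^\beta .
\]
\end{lemma}
\begin{IEEEproof}
Replace all kernels at and below the nodes of $\mathcal B$ by identity maps.
An identity map passes the value of $\Phi$ unchanged to each child. In the
new tree, let $S_w$ be the sum of $\Phi$ over the leaves of the subtree
rooted at $w$. The sum in the lemma is the value of $S$ at the root.

Put $g_\beta(t)=\min(t,\eta^{1-\beta}t^\beta)$. For $M\ge1$ we have
$g_\beta(Mt)\ge M^\beta g_\beta(t)\ge M^\beta g(t)$. We prove
\[
S_w\ge g_\beta(M_w\Phi_w)
\]
by induction from the leaves. If $M_w\Phi_w<A$, which includes every leaf,
then $w$ is at or below $\mathcal B$. So $S_w=M_w\Phi_w$ and the claim holds.

Otherwise, descend from $w$ to the first depth at which the product $K$ of
the kernel sizes satisfies $K\Phi_w\ge A$. Since $\Phi_w<A$, this depth is
strictly below $w$, and $K\Phi_w<A\ell$. Let $M=M_w/K$, and let $i$ range
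over the descendants of $w$ at this depth. Then
\begin{align*}
S_w&\stackrel{(a)}{\ge}\sum_ig_\beta(M\Phi_i)\ge M^\beta\sum_ig(\Phi_i)\\
&\stackrel{(b)}{\ge}M^\beta\lambda\sqrt{\eta K\Phi_w}
\stackrel{(c)}{\ge}\eta^{1-\beta}(MK\Phi_w)^\beta\ge g_\beta(M_w\Phi_w).
\end{align*}
Step (a) is the induction hypothesis, and (b) combines (F1) with \eqref{adm}.
Step (c) uses
$\lambda=(A\ell/\eta)^{\beta-1/2}\ge(K\Phi_w/\eta)^{\beta-1/2}$. At the root,
$g_\beta(N\Phi(W))\ge\min(\eta,\Phi(W))N^\beta$.
\end{IEEEproof}

To pass to the rate, we view each subtree as an outer code of length $M_w$
used over $W_w$, as in \cite{Tri}. To it we apply the standard
information-spectrum converse \cite{Han}. Let $F_w$ be the sum of the
logarithms of the alphabet sizes of the frozen leaves below $w$, and put
\[
d_w=F_w-M_wH_w .
\]
By the conservation law, $d_w$ is the sum of $d$ over the children of $w$. At
the root it equals $N(I(W)-R)$. Write $L=\log N$.

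\begin{lemma}\label{outer}
Suppose $P_e\le\epsilon<\frac12$. There are $c_2>0$ and $C_2\ge1$, depending
only on $q$ and $\epsilon$, such that every node satisfies
\[
d_w\ge c_2\sqrt{M_w\Phi_w}-C_2L .
\]
\end{lemma}
\begin{IEEEproof}
Let $T_w$ be the sum of $\imath$ over the $M_w$ copies of $W_w$. Its variance
is $\sigma^2=M_wV_w\ge M_w\Phi_w$. Fix the outputs of these copies, and
consider the decoder's list after the last leaf below $w$. By (F2), this list
now depends only on the frozen symbols below $w$. So at most $N2^{F_w}$ input
sequences at $w$ lead to success. With $\gamma=(\frac12-\epsilon)/2$, this
gives
\[
1-\epsilon\le\Pr\big(T_w\le F_w+L+\log(1/\gamma)\big)+\gamma .
\]
Equivalently, $x=d_w+L+\log(1/\gamma)$ satisfies
\begin{equation}\label{quant}
\Pr(T_w-\E T_w\le x)\ge\tfrac12+\gamma .
\end{equation}

By \eqref{tail}, there is $b=O_q(L)$ such that
$\E[|\imath-H_w|^3;|\imath-H_w|>b]\le1/N$. So the right side of \eqref{BE}
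for $T_w$ is at most $(b\sigma^2+1)/\sigma^3$. This is at most $\gamma/2$
when $\sigma\ge C'L$, for a suitable $C'=C'(q,\epsilon)$. In that case
\eqref{quant} gives $x\ge c_2\sigma$ with
$c_2=Q^{-1}(\frac12-\frac\gamma2)>0$. If $\sigma<C'L$, then \eqref{quant} and
Chebyshev's inequality give $x\ge-2\sigma\ge c_2\sigma-(2+c_2)C'L$.
\end{IEEEproof}

We now combine the two lemmas. Put
\[
m=\max\big(A,(3C_2c_2^{-1}\log q)^2\big)\,\ell^2L^4,
\]
and call a node $w$ \emph{heavy} if $M_w\Phi_w\ge m$. No leaf is heavy. Since
$\ell\le N^{1/3}$ and $\Phi(W)>0$, the root is heavy once $N\ge N_0$. Define
three sets of nodes:
\begin{itemize}
\item $\mathcal T$ consists of the heavy nodes all of whose ancestors are
heavy;
\item $\mathcal E$ consists of the nodes of $\mathcal T$ with no child in
$\mathcal T$;
\item $\mathcal B$ consists of the nodes outside $\mathcal T$ whose parent is
in $\mathcal T$.
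\end{itemize}
We have $|\mathcal T|\le n|\mathcal E|\le L|\mathcal E|$, and every node has
at most $\ell\log q$ children. Hence
$|\mathcal B|\le|\mathcal E|\,\ell L\log q$.

The nodes of $\mathcal E$, together with the nodes of $\mathcal B$ whose
parent is not in $\mathcal E$, meet every root-to-leaf path exactly once.
Summing Lemma~\ref{outer} over them gives
\begin{align*}
N(I(W)-R)&\ge c_2\sqrt m\,|\mathcal E|-C_2L(|\mathcal E|+|\mathcal B|)\\
&\ge C_2|\mathcal E|\,\ell L^2\log q\ \ge\ |\mathcal B| .
\end{align*}
No node of $\mathcal B$ is heavy, so Lemma~\ref{cut} gives
$m|\mathcal B|\ge\min(\eta,\Phi(W))N^\beta$. Therefore
\begin{equation}\label{final}
I(W)-R\ge\frac{\alpha N^{\beta-1}}{\ell^2\log^4N},
\end{equation}
where $\alpha>0$ and $N_0$ depend only on $W$, $q$, $\epsilon$ and the
triple.

For the triple of Lemma~\ref{general}, $\beta-\frac12$ is at least an
absolute constant times $1/(q^2\ln(q\ell))$. Since
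$1/(1-\beta)\ge2+4(\beta-\frac12)$, the bound \eqref{final} implies
\eqref{gap}. \hfill$\blacksquare$

\section{Proof of Theorem~\ref{sharp}}\label{proof2}
By \eqref{PhiH}, $0<I(W)<1$ implies $\Phi(W)>0$. Apply \eqref{final} with a
triple from Lemma~\ref{binary}, and let $N\to\infty$. We obtain
\[
\mu^*(W,\ell)\ge2+\frac{4\ln\lambda}{\ln(A\ell/\eta)} .
\]
The triple depends on neither $W$ nor $\ell$, and $\lambda<\kappa$ is
arbitrary. This is the lower bound in \eqref{law}.

For the upper bound we follow \cite{GRY,WD} in selecting a kernel for each
node by a random coding argument. To get the exact constant, we track
$\sqrt V$ and show that the synthesized channels are nearly erasure channels.
In this section $\ell$ exceeds an absolute constant, and $C$ denotes absolute
constants.

\subsection{Unpolarized channels}
Every binary-input channel satisfies
\begin{equation}\label{VZ}
V\le H(1-H)+C(Z-H).
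\end{equation}
To see this, let $h_2$ be the binary entropy function and let
$k(p)=p\log^2p+(1-p)\log^2(1-p)$. Then $V-H(1-H)$ is the average of $k-h_2$
over the posteriors, and $Z-H$ is the average of $2\sqrt{p(1-p)}-h_2(p)$. The
latter function is positive on $(0,\frac12)$, since
$h_2(p)\le(4p(1-p))^{1/\ln4}$ \cite{Top}. It is of order $\sqrt p$ at $0$ and
of order $(1-2p)^2$ at $\frac12$. At these points, $k-h_2$ is $O(p\log^2p)$
and $O((1-2p)^2)$, respectively. So the ratio of the two functions is
bounded, which proves \eqref{VZ}.

Put $u(W)=\min(Z(W),I(W))$. By \eqref{VZ}, $V\le Cu$.

\begin{lemma}\label{random}
Let $W$ have binary input, and let $\sigma=\sqrt{\ell V(W)}$. There is a
linear kernel of size $\ell$ such that
\[
\sum_i\sqrt{V_i}\le\kappa\sigma+C\ell^{1/4}\log^3\ell ,
\]
and $u_i\le\ell^{-40}$ for all but $C(\sigma+1)\log^2\ell$ indices $i$.
\end{lemma}
\begin{IEEEproof}
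Let $b=100\log\ell$. Truncate each $\imath^{(j)}$ at $b$, and use
\eqref{tail} and Bernstein's inequality. This gives
\begin{equation}\label{conc}
\Pr(|T-\E T|>w)\le\ell^{-50}
\end{equation}
with $w=C(\sigma+1)\log^2\ell\ge b$. Let $J$ be the set of indices with
$|i-\E T|\le2w$.

Choose the kernel uniformly among the invertible binary matrices. For
$x\ne x'$, the images of $x$ and $x'$ agree in the first $i$ coordinates with
probability at most $2^{-i}$.

\emph{An upper bound on $Z_i$.} We have $Z_i=\sum2\sqrt{p_0p_1}$. The sum is
over the outputs $(y,u^{i-1})$, and $p_a$ is the joint probability of the
output and of $U_i=a$. Write $p_a=p_a'+p_a''$, where $p_a'$ comes from the
pairs $(x,y)$ with $T>i-b$. Then
\[
2\sqrt{p_0p_1}\le p_0'+p_1'+2\sqrt{p_0''p_1}+2\sqrt{p_1''p_0}.
\]
Hence $Z_i\le F_i+R_i$, where $F_i=\Pr(T>i-b)$ and
\[
R_i=2\sum_{(x,y):\,T\le i-b}\sqrt{P(x,y)\,\bar p(x,y)} .
\]
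Here $\bar p(x,y)$ is the total probability of the pairs $(x',y)$ such that
the image of $x'$ first differs from that of $x$ in coordinate $i$. Its mean
over kernels is at most $2^{1-i}P(y)$. For $T\le i-b$, this is at most
$2^{1-b}P(x,y)$. By Jensen's inequality, the mean of $\sum_iR_i$ is at most
$3\ell^{-49}$.

\emph{An upper bound on $I_i$.} Let $k$ be the number of indices
$i<\E T-2w$. For fixed $(x,y)$, the posterior probability of the true $U^k$
has mean at most $2^{-T}+2^{-k}$ over kernels. By Jensen's inequality and
\eqref{conc}, the mean of $\sum_{i\le k}I_i=k-H(U^k|Y^\ell)$ is at most
\[
\E\log(1+2^{k-T})\le2^{1-w}+(\ell+1)\ell^{-50}\le3\ell^{-49}.
\]
(If $k=0$, the sum is empty and there is nothing to bound.)

Fix a kernel with $\sum_iR_i+\sum_{i\le k}I_i\le6\ell^{-49}$. By
\eqref{conc}, $F_i\le\ell^{-50}$ for $i>\E T+2w$. So $u_i\le\ell^{-40}$ for
all $i\notin J$. These indices contribute $O(1)$ to $\sum_i\sqrt{V_i}$.

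\emph{The indices in $J$.} Put $D_i=F_i+R_i-H_i$, so that
$D_i\ge Z_i-H_i\ge0$. We have $\sum_iF_i\le\E T+b$ and $\sum_iH_i=\E T$.
Hence $\sum_i(D_i+R_i)\le b+1$. Since $|H_i-F_i|\le D_i+R_i$, \eqref{VZ}
gives
\[
V_i\le F_i(1-F_i)+C(D_i+R_i).
\]
Suppose $\sigma\ge1$, and let $Q_i=Q((i-b-\E T)/\sigma)$. By \eqref{tail},
the third absolute central moments of the $\imath^{(j)}$ add up to at most
$b\sigma^2+1$. So $|F_i-Q_i|\le2b/\sigma$ by \eqref{BE}. By the
Cauchy--Schwarz inequality,
\[
\sum_{i\in J}\sqrt{V_i}\le\sum_i\sqrt{Q_i(1-Q_i)}
+|J|\sqrt{2b/\sigma}+C\sqrt{|J|b}.
\]
The function $\sqrt{Q(1-Q)}$ is unimodal and at most $\frac12$, so the first
sum on the right is at most $\kappa\sigma+1$. The other terms are
$O(\sqrt\sigma\log^3\ell)$, and $\sigma=O(\sqrt\ell)$. If $\sigma<1$, the
left side is at most $C|J|=O(\log^2\ell)$.
\end{IEEEproof}

\subsection{Nearly polarized channels}
Define $z(W)\in[0,\infty]$ by $u(W)=\ell^{-z(W)}$.

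\begin{lemma}\label{edge}
If $z=z(W)\ge20$, there is a linear kernel of size $\ell$ for which one
synthesized channel has $z_i\ge z-2$ and all others have $z_i\ge2z-3$.
\end{lemma}
\begin{IEEEproof}
Suppose $u(W)=Z(W)=Z$. Take $U_1=X_1\oplus\dots\oplus X_\ell$ and $U_i=X_i$
for $i\ge2$. Subadditivity of the square root gives
\[
Z_i\le\sum_d\sum_{x,y}\sqrt{P(x,y)P(x\oplus d,y)}=\sum_dZ^{|d|}.
\]
Here $d$ ranges over the vectors whose image has its first nonzero entry in
coordinate $i$, and $|d|$ is the Hamming weight. For $i\ge2$ all such $d$
have weight at least $2$. So $Z_1\le2\ell Z$, and $Z_i\le(\ell Z)^2$ for
$i\ge2$.

Suppose $u(W)=I(W)=I$. Take $U_i=X_i\oplus X_\ell$ for $i<\ell$ and
$U_\ell=X_\ell$. Conservation gives $I_\ell\le\ell I$. Let
$\chi=\E(P(0|Y)-P(1|Y))^2$, so that $\chi\le2I$ by Pinsker's inequality.
Jensen's inequality and Parseval's identity give
\begin{align*}
\sum_{i<\ell}I_i&\le\log\E\Big[2^{\ell-1}\sum_{u^{\ell-1}}
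P(u^{\ell-1}|Y^\ell)^2\Big]\\
&=\log\sum_{|d|\text{ even}}\chi^{|d|}\le6\ell^2I^2\le\ell^3I^2 .
\end{align*}
\end{IEEEproof}

\subsection{The code}
Use the kernel of Lemma~\ref{edge} at the nodes with $z\ge20$, and that of
Lemma~\ref{random} at all other nodes. Put
\[
\omega=\min\big(1,(20/z)^{2\ln\ell}\big),\qquad
\Psi=\sqrt V+\ell^{-1/8}\omega .
\]
We claim that every node and its children satisfy
\begin{equation}\label{drift}
\sum_i\Psi_i\le\Lambda\Psi,\qquad\Lambda=(\kappa+\ell^{-1/9})\sqrt\ell .
\end{equation}

Suppose $z\ge20$. Then one child has $z_i\ge0.9z$, and the others have
$z_i\ge1.85z$. Since $2\ln(1/0.9)<0.22$ and $2\ln1.85>1$, we get
$\sum_i\omega_i\le(\ell^{0.22}+1)\omega$. From $V_i\le Cu_i$ and
$\omega=\ell^{-2\ln(z/20)}$ we get
\[
\sum_i\sqrt{V_i}\le C\ell^{2-z/2}\le\ell^{-1/8}\omega .
\]
Hence $\sum_i\Psi_i\le(\ell^{0.22}+2)\Psi\le\Lambda\Psi$.

Suppose $z<20$. Then $\omega=1$ and $\sqrt\ell\,\Psi=\sigma+\ell^{3/8}$. A
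child with $z_i\ge40$ has $\omega_i\le1/\ell$. So Lemma~\ref{random} gives
\begin{align*}
\sum_i\Psi_i&\le\kappa\sigma+C\ell^{1/4}\log^3\ell
+C\ell^{-1/8}(\sigma+1)\log^2\ell\\
&\le(\kappa+\ell^{-1/9})(\sigma+\ell^{3/8}).
\end{align*}
This proves \eqref{drift}. For $N=\ell^n$, the sum of $\Psi$ over the leaves
is therefore at most $C\Lambda^n$.

Freeze the leaves with $Z>N^{-2}$. The SC error probability is at most the
sum of $Z$ over the other leaves \cite{Ari09}, so $P_e\le1/N$. By
conservation, $N(I(W)-R)$ is at most the sum of $I$ over the frozen leaves.
Those with $I\le N^{-2}$ contribute at most $1/N$. The others have $z<2n$,
and hence $\Psi\ge\ell^{-1/8}n^{-2\ln\ell}$. It follows that
\[
N(I(W)-R)\le\frac1N+C\ell^{1/8}n^{2\ln\ell}\Lambda^n .
\]
Letting $n\to\infty$ with $\ell$ fixed gives
\[
\frac1{\mu^*(W,\ell)}\ge\frac12-\frac{\ln(\kappa+\ell^{-1/9})}{\ln\ell},
\]
which is the upper bound in \eqref{law}. \hfill$\blacksquare$

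\section{Open problems}\label{open}
1) Our bounds are sharp only for large kernels. For Ar\i kan's kernel they do
not improve the numerical values in \cite{GHU,HAU}. They also do not decide
whether its exponent exists as a limit on every BMS channel, or whether it is
the same on all channels other than the BEC.

2) Theorem~\ref{sharp} shows that the dependence on $\ell$ in \eqref{gap} has
the right order. We do not know the right dependence on $q$. In
Section~\ref{proof2} we only prove that the kernels exist, and do not bound
the time needed to find them. An explicit sequence of kernels attaining
$\kappa$ would be of interest.

3) Facts (F1) and (F2) require the transform to split along a tree.
Transforms with overlapping windows, such as convolutional polar codes
\cite{FHP}, are not covered. It is natural to ask whether their exponent also
stays above $2$ when the window is bounded.

\end{document}
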